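# Nonlinear Landau Damping for the Vlasov–Benney Equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Vlasov–Benney equation is the Vlasov equation with a repulsive delta interaction. Its force loses a derivative, which places it outside the Mouhot–Villani theory of Landau damping. We prove that, on the circle, small analytic perturbations of any Penrose-stable analytic equilibrium give global solutions whose density relaxes exponentially, and we compute the final state. We also prove that analyticity cannot be weakened. In every Sobolev class of order at least 3 and every non-analytic Gevrey class, the data whose density relaxes, even in time average, are nowhere dense. The required width of analyticity in velocity is proportional to the size of the perturbation. The proof adapts the height-field method of Hübner and Doyon for generalized hydrodynamics: the equation becomes a fixed-point problem in which space and time are parameters, and whose contraction rate does not depend on time.

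## 1 Introduction

A collisionless plasma can return to spatial homogeneity without any dissipation. This is Landau damping. Its nonlinear theory is due to Mouhot and Villani [1], who treat Vlasov equations on the torus whose interaction potential has Fourier coefficients $O(|k|^{-1-\gamma})$ with $\gamma\ge1$. Thus the interaction is at most as singular as the Coulomb one. Bedrossian, Masmoudi and Mouhot [2] showed that data with Fourier decay $e^{-|(k,\eta)|^s}$, $s>1/(2+\gamma)$, suffice; see [3] for another proof and [4] for the Coulomb endpoint. In the opposite direction, there are undamped waves at low Sobolev regularity [5], and long chains of echoes at any finite regularity [6].

In this paper we consider the delta interaction,
$$
\partial_tf+v\,\partial_xf-\partial_x\rho\,\partial_vf=0,\qquad \rho(t,x)=\int f(t,x,v)\,dv, \tag{1}
$$
with $x\in\mathbb T=\mathbb R/2\pi\mathbb Z$ and $v\in\mathbb R$. This is the Vlasov–Benney, or Vlasov–Dirac–Benney, equation. It describes the ions of a quasineutral plasma, and it is the kinetic form of Benney's long-wave equations [7–9]. It is solvable for short times for analytic data [10], and for Sobolev data satisfying a stability condition at each point [11,12]. Without such a condition it is ill-posed in Sobolev spaces [13,14].

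The natural question is whether Landau damping holds for (1). Here $\gamma=-1$, so that the condition of [2] would read $s>1$, which is more than analyticity. We are not aware of an earlier answer in either direction.

Our purpose is to settle this question in one dimension. We show the following.

- Small analytic perturbations of a stable equilibrium give global solutions, which are exponentially damped.
- The final homogeneous state is an explicit function of the initial data.
- Below analytic regularity, damping fails for an open dense set of data.
- A perturbation of size $\varepsilon$ needs, in general, a strip of analyticity of width proportional to $\varepsilon$, and such a strip suffices.

The strategy is taken from the work of Hübner and Doyon [15] on the generalized hydrodynamics (GHD) equation. They integrate a continuum of conserved densities into *height fields* and use these to build coordinates in which the motion is free. At each $(t,x)$ this gives a contracting equation for a function of momentum. We do the same for (1). The height fields are now complex, and the Hilbert transform takes the place of the scattering kernel.

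The underlying algebra is classical. The conserved densities are Benney's [7–9], and Gibbons and Kodama [16] used Hamilton–Jacobi theory to solve dispersionless Lax equations formally. Takasaki and Takebe [17] describe solutions by a Riemann–Hilbert problem for a canonical pair, and the Liouville argument in Section 6.1 is of their type. Related nonlinear Riemann–Hilbert problems appear in [18,19]. What we add is the construction of the problem from periodic Cauchy data, the estimates uniform in time, and the obstruction to damping.

Section 2 states the results and Section 3 derives the fixed-point problem informally. Section 4 collects the analytic tools, Section 5 solves the fixed-point problem and Section 6 proves damping. Section 7 deduces the final state and the negative results from the conservation laws. We conclude in Section 8.

## 2 Setup and summary of the main results

### 2.1 Setup and assumptions

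We write $\langle G\rangle$ for the mean over $\mathbb T$, and $\Pi G=G-\langle G\rangle$. Our Fourier convention is $G(x,v)=\sum_k\int\hat G(k,\eta)e^{i(kx+\eta v)}d\eta$. For $\sigma,\tau>0$ let
$$
\|G\|_{\sigma,\tau}=\sum_k\int e^{\tau|k|+\sigma|\eta|}|\hat G(k,\eta)|\,d\eta,\qquad
|G|_{\sigma,\tau}=\sup_{|\operatorname{Im}x|\le\tau,\ |\operatorname{Im}v|\le\sigma}(1+|v|)^3|G(x,v)|.
$$
The Cauchy transform in velocity is
$$
\mathcal C\phi(p)=\int\frac{\phi(v)}{p-v}\,dv=-2\pi i\int_0^\infty\hat\phi(\eta)e^{i\eta p}\,d\eta,\qquad \operatorname{Im}p>0. \tag{2}
$$
On the real axis we take its boundary values. There $\operatorname{Im}\mathcal C\phi=-\pi\phi$ for real $\phi$.

A *classical solution* of (1) is a real $C^1$ solution for which $(1+v^2)(|f|+|\partial_xf|+|\partial_vf|)$ is bounded on bounded time intervals. It is an *analytic solution* if, on each bounded time interval, $|f(t)|_{s,s}$ is bounded for some $s>0$.

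**Assumptions.** *The equilibrium $\mu(v)$ is real on $\mathbb R$, and is holomorphic and $O((1+|v|)^{-3})$ in a strip around $\mathbb R$. It satisfies the Penrose condition*
$$
D(p):=1+\partial_p\mathcal C\mu(p)\ne0\qquad\text{for }\operatorname{Im}p\ge0. \tag{P}
$$

No smallness of $\mu$ is required. Every Maxwellian is admissible, and so is $\mu=0$.

### 2.2 Main results

**Theorem 1 (Global existence and Landau damping).** *There are $\sigma_0,\delta_0,C>0$, depending only on $\mu$, with the following property. Let $0<\sigma\le\sigma_0$ and $0<\tau\le1$, and let $g$ be real with*
$$
\delta:=\frac{\|g\|_{\sigma,\tau}}{\sigma\tau}\le\delta_0,\qquad |g|_{\sigma,\tau}<\infty .
$$
*Then (1) has a unique analytic solution for $t\in\mathbb R$ with initial datum $f_0=\mu+g$. The Fourier coefficients of its density satisfy*
$$
|\hat\rho_k(t)|\le C(\delta+|g|_{\sigma,\tau})\,e^{-|k|(\tau+\sigma|t|)/2},\qquad k\neq0. \tag{3}
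$$
*Further, there are functions $f_\pm$ such that the profile $h(t,y,v)=f(t,y+vt,v)$ satisfies*
$$
\|h(t)-\mu\|_{\sigma/2,\tau/2}\le C\delta,\qquad
\|h(t)-f_\pm\|_{\sigma/5,\tau/5}\le C\delta e^{-\sigma|t|/4}\quad(\pm t\ge0). \tag{4}
$$

For real $\phi\in L^2\cap L^\infty$ and large $\operatorname{Im}\lambda$, let $p_\phi(\lambda)$ be the solution of $p+\mathcal C\phi(p)=\lambda$ with large imaginary part (Lemma 9). The function $p_\phi$ determines $\mathcal C\phi$, hence $\phi$.

**Theorem 2 (The final state).** *In Theorem 1 we have $\langle f_+\rangle=\langle f_-\rangle=:f_\infty$. This function is the weak limit of $f(t,x,\cdot)$ as $t\to\pm\infty$, for every $x$, and it is determined by*
$$
p_{f_\infty}(\lambda)=\frac1{2\pi}\int_{\mathbb T}p_{f_0(x,\cdot)}(\lambda)\,dx\qquad(\operatorname{Im}\lambda\text{ large}). \tag{5}
$$

For the negative results we use a very weak notion of damping. We call $f_0$ *damped* if it is the initial datum of some classical solution on $[0,\infty)$ with
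$$
\liminf_{T\to\infty}\frac1T\int_0^T\langle|\Pi\rho(t)|\rangle\,dt=0. \tag{6}
$$
Let $\omega$ be non-decreasing and subadditive on $[0,\infty)$, with $\omega(r)\ge3\log(1+r)$ and $\omega(r)=o(r)$ as $r\to\infty$. Let $\mathcal X_\omega$ be the set of non-negative $f_0$ for which
$$
\Big(\sum_k\int e^{2\omega(|k|+|\eta|)}\,\big|\widehat{(1+v^2)f_0}(k,\eta)\big|^2d\eta\Big)^{1/2}<\infty,
$$
with the distance given by this norm. The choice $\omega(r)=s\log(1+r)$, $s\geq3$, gives Sobolev classes. The choice $\omega(r)=ar^s+3\log(1+r)$, $0<s<1$, gives Gevrey classes.

**Theorem 3 (Failure below analytic regularity).** *For every such $\omega$, the damped data are nowhere dense in $\mathcal X_\omega$. In particular, if $\mu\ge0$, every neighbourhood of $\mu$ in $\mathcal X_\omega$ contains a non-empty open set of data that are not damped.*

**Theorem 4 (Optimality of the width).** *Let $\mu\ge0$. There are $\sigma_1,\tau_1,C_1>0$ such that, for all $0<\sigma\le\sigma_1$ and $0<\tau\le\tau_1$, some datum $\mu+g\ge0$ with $\|g\|_{\sigma,\tau}\le C_1\sigma$ and $|g|_{\sigma,\tau}<\infty$ is not damped.*

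Thus, at fixed small $\tau$, the smallness condition of Theorem 1 is optimal up to a constant. For a datum that is not damped, either no global classical solution exists, or every such solution violates (6). We do not decide which case occurs.

## 3 Derivation of the fixed-point problem

This section is informal, and the proofs use none of its claims.

### 3.1 The equation in conservation form

The function $\lambda=p+\mathcal Cf(t,x,p)$ obeys the same transport equation as $f$, with $p$ in place of $v$. Hence its inverse $p(t,x,\lambda)$ satisfies
$$
\partial_tp+\partial_x\big(\tfrac12p^2+\rho\big)=0. \tag{7}
$$
This is one conservation law for each $\lambda$. We relabel these laws by the conserved mean $q=\langle p\rangle$, and write $p=P(t,x,q)$ and $\lambda=\Lambda(q)$.

### 3.2 Solution via height fields

The height field $N(t,x,q)$ of (7) is defined by $\partial_xN=P$ and $\partial_tN=-P^2/2-\rho$. This is the Hamilton–Jacobi equation of a particle. Therefore $m=\partial_qN$ and $q$ are canonical coordinates which are constant along trajectories. They are the analogue of the free coordinates of GHD.

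Let $\Psi(x,v)=(m,q)$ be these coordinates at $t=0$; they can be computed from $f_0$. Let $(X,V)$ be the initial point of the trajectory through $(t,x,v)$. Then $(m,q)(t,x,v)=\Psi(X,V)$. The left-hand side should be holomorphic for $\operatorname{Im}v>0$ and asymptotic to $(x-vt,v)$.

Write the image of the real phase space under $\Psi$ as a graph $\{\xi+iK(\xi)\}$ over real $\xi$. Real and imaginary parts of a decaying holomorphic function are related by the Hilbert transform $\mathbf T$, with symbol $i\operatorname{sgn}\eta$. We arrive at
$$
\xi(t,x,v)=(x-vt,v)+\mathbf T\,K(\xi(t,x,\cdot))(v). \tag{8}
$$
This should be compared with the equation $\hat X=x+\mathbf T\hat N_0(\hat X-vt)$ of [15]. As there, $t$ and $x$ are only parameters. Following the terminology of [15], we call $K$ the *seed*.

### 3.3 Discussion

In the variables $(y,v)=(x-vt,v)$, the operator $\mathbf T$ has symbol $i\operatorname{sgn}(\eta-kt)$. It has modulus one and converges as $t\to\pm\infty$. These two facts give, respectively, global existence and damping.

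Analyticity is needed to construct the seed. The height field integrates $P(0,y,q)$ over $y$ at fixed $q$. When $P$ is real at one point, it leaves the real axis at other points, by an amount comparable to the perturbation. So $f_0$ must be continued into a strip of that width.

## 4 Mathematical setup and Cauchy transform

In Sections 4–6, $C$ denotes constants depending only on $\mu$, and $\delta_0$ is decreased finitely many times. Constants in $O(\cdot)$ statements at large velocity may also depend on $g,\sigma,\tau$.

### 4.1 Notations and spaces of functions

For $j=0,\dots,10$, let $A_j$ be the Banach algebra with norm $\|G\|_j=\|G\|_{j\sigma/10,\,j\tau/10}$. Its elements extend to the strip
$$
\mathcal S_j=\{|\operatorname{Im}y|\le j\tau/10,\ |\operatorname{Im}v|\le j\sigma/10\},
$$
where they are bounded by their norm. Let $A_j^+$ be the closed subalgebra on which $\hat G=0$ for $\eta<0$. Its elements extend, with the same bound, to all $\operatorname{Im}v\ge-j\sigma/10$. Real and imaginary parts are taken for real $(y,v)$ and then continued holomorphically; this does not increase the norms.

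For a pair $u=(u_1,u_2)$ we set
$$
\|u\|_j=\max(\|u_1\|_j/\tau,\ \|u_2\|_j/\sigma),\qquad G[u]=G\circ(\mathrm{id}+u).
$$
We use the Paley–Wiener theorem in the following form, obtained from Plancherel's theorem on shifted lines and the Cauchy–Schwarz inequality. A function holomorphic and $O((1+|v|)^{-1})$ in a strip has finite norm $\|\cdot\|$ for every smaller strip. If the bound holds in an upper half-plane, its spectrum lies in $\eta\ge0$.

**Lemma 1 (Substitution).** *If $G\in A_{j+1}$ and $\|u\|_j,\|u'\|_j\le1/20$, then*
$$
\|G[u]\|_j\le\|G\|_{j+1},\qquad \|G[u]-G[u']\|_j\le20\|G\|_{j+1}\|u-u'\|_j .
$$
*If $G$ and $u$ are both real, or both in $A_j^+$, then so is $G[u]$.*

*Proof.* Expand $G[u]=\sum_\alpha\partial^\alpha G\,u^\alpha/\alpha!$. With $\kappa=\tau|k|+\sigma|\eta|$, we have
$$
\sum_\alpha\frac{\|\partial^\alpha G\|_j}{\alpha!}(\tau d)^{\alpha_1}(\sigma d)^{\alpha_2}=\sum_k\int e^{(j/10+d)\kappa}|\hat G|\,d\eta .
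$$
At $d=1/20$ this bounds the series. Its derivative in $d$ bounds the Lipschitz constant, and $\kappa\le20e^{\kappa/20}$. The last claim holds term by term. ∎

**Lemma 2 (Contraction).** *Let $a$ be a pair with $\|a\|_{j+1}\le1/40$, and let $\mathbf L$ be a Fourier multiplier with symbol bounded by $1$. Then $u=\mathbf L(a[u])$ has a unique solution with $\|u\|_j\le1/20$, and $\|u\|_j\le\|a\|_{j+1}$. If $a$ is in $A_{j+1}^+$, then $u$ is in $A_j^+$. If $a$ is real and $\mathbf L$ preserves real functions, then $u$ is real.*

*Proof.* By Lemma 1, the map preserves the ball and contracts at rate $1/2$. Iterate from $u=0$. ∎

For $\mathbf L=-1$ the equation says that $(\mathrm{id}+a)\circ(\mathrm{id}+u)=\mathrm{id}$.

Let $\mathcal W$ be the algebra of functions of $v$ alone with norm $\int|\hat\phi|\,d\eta$. Let $\mathcal W^+$ be its subalgebra with spectrum in $[0,\infty)$. Elements of $\mathcal W$ tend to zero at infinity.

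**Lemma 3 (Real elements).** *If $a,b\in\mathcal W^+$ and $va+b$ is real, then $va+b$ is constant.*

*Proof.* Its distributional spectrum lies in $[0,\infty)$ and is symmetric, so it is a polynomial. It is also $o(|v|)$. ∎

In particular, an element of $\mathcal W^+$ is determined by its imaginary part.

### 4.2 Properties of the Cauchy transform

By (2), $\mathcal C$ maps $A_j$ to $A_j^+$ with norm at most $2\pi$. Suppose $\phi$ is holomorphic and $O((1+|v|)^{-3})$ for $|\operatorname{Im}v|\le s$. Move the contour to $\operatorname{Im}v=-s$ and use $\frac1{p-v}=\frac1p+\frac v{p(p-v)}$. This gives
$$
\mathcal C\phi(p)=\frac1p\int\phi\,dv+O(|p|^{-2}),\qquad \operatorname{Im}p\ge-s',\quad s'<s. \tag{9}
$$
By (9), Cauchy's estimate and (P), $D$ is bounded away from zero in a half-plane slightly larger than the upper one, and $1/D-1=O(|p|^{-1})$ there. We may therefore fix $\sigma_0\le1/2$ such that:

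- the decay of $\mu$ holds for $|\operatorname{Im}v|\le 4\sigma_0$;
- the Fourier transforms of $\mu$ and $1/D-1$ are integrable against $e^{3\sigma_0|\eta|}$.

The second transform is supported in $\eta\ge0$.

**Lemma 4 (Transport).** *Let $f$ have the regularity and decay of a classical solution, and satisfy $\partial_tf+v\partial_xf+F\partial_vf=0$ with $F(t,x)$ continuous. Then $\lambda=p+\mathcal Cf$ satisfies*
$$
\partial_t\lambda+p\,\partial_x\lambda+F\,\partial_p\lambda=F+\partial_x\rho,\qquad\operatorname{Im}p>0 .
$$

*Proof.* Apply $\mathcal C$, using $\mathcal C(v\phi)=p\,\mathcal C\phi-\int\phi\,dv$ and $\mathcal C(\partial_v\phi)=\partial_p\mathcal C\phi$. ∎

## 5 The fixed-point problem

**In this section and the next, the hypotheses of Theorem 1 are in force.** We write $\lambda_0(y,p)=p+\mathcal Cf_0(y,p)$ and $\rho_0=\int f_0\,dv$.

### 5.1 The height field and the seed

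We first construct the initial conserved densities $P=q+U(y,q)$.

**Lemma 5 (Conserved densities).** *There are $U\in A_9^+$ with $\langle U\rangle=0$, and $\ell\in A_9^+$ independent of $y$, such that*
$$
\lambda_0\big(y,q+U(y,q)\big)=q+\ell(q)=:\Lambda(q). \tag{10}
$$
*Moreover $\|U\|_9\le C\|g\|_{10}$ and $\|U+D^{-1}\Pi\mathcal Cg\|_9\le C\delta\|g\|_{10}$.*

*Proof.* It suffices to solve
$$
U=-\Pi\,\mathcal Cf_0(y,q+U) \tag{11}
$$
and to put $\ell=\langle\mathcal Cf_0(y,q+U)\rangle$. Let $\mathcal R(U)=\sum_{n\ge2}(\mathcal C\mu)^{(n)}U^n/n!$. For $U$ of mean zero, (11) is equivalent to
$$
U=-D^{-1}\Pi\big(\mathcal R(U)+(\mathcal Cg)[(0,U)]\big).
$$
Multiplication by $D^{-1}$ preserves the mean-zero part of $A_9^+$, with norm at most some $d=d(\mu)$. In that space consider the ball of radius $\beta=4\pi d\|g\|_{10}\le\sigma/20$. At $U=0$ the right-hand side has norm at most $\beta/2$.

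Since $\|(\mathcal C\mu)^{(n)}\|_9\le Cn!(2\sigma_0)^{-n}$, the map $\mathcal R$ has Lipschitz constant at most $C\beta$ on the ball. By Lemma 1, the other term has Lipschitz constant at most $40\pi\|g\|_{10}/\sigma$. So the right-hand side contracts at rate $C\delta\le1/2$ and preserves the ball. Both estimates follow. ∎

Let $S$ be the mean-zero primitive of $U$ in $y$, so that $qy+S$ is the initial height field. Then $\|S\|_9\le C\delta\sigma\tau$ and $\|\partial_qS\|_8\le C\delta\tau$. Using Lemmas 1 and 2, define
$$
\psi_2=-U[(0,\psi_2)],\qquad\psi_1=(\partial_qS)[(0,\psi_2)],\qquad\Psi=\mathrm{id}+\psi .
$$
The pair $\psi$ lies in $A_7^+$, with $\|\psi\|_7\le C\delta$. Define further the real pairs
$$
\theta=-(\operatorname{Re}\psi)[\theta],\qquad K=(\operatorname{Im}\psi)[\theta],\qquad\|\theta\|_6,\ \|K\|_6\le C\delta .
$$
On the real plane with norm $\max(|y|/\tau,|v|/\sigma)$, the map $\operatorname{Re}\psi$ has Lipschitz constant $C\delta<1$. Hence $\mathrm{id}+\operatorname{Re}\psi$ is a bijection, with inverse $\Theta=\mathrm{id}+\theta$, and
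$$
\Psi\circ\Theta=\mathrm{id}+iK. \tag{12}
$$

**Lemma 6 (Properties of the seed).** *We have $\det\nabla\Psi=1$ and $\Lambda\circ\Psi_2=\lambda_0$. Further, $vK$ lies in $A_5$.*

*Proof.* The point $(m,q)=\Psi(y,v)$ satisfies $v=q+\partial_yS(y,q)$ and $m=y+\partial_qS(y,q)$. Therefore
$$
dy\wedge dv=(1+\partial_y\partial_qS)\,dy\wedge dq=dm\wedge dq .
$$
The second claim is (10), continued to complex $q$.

By (9) and (11), $U=-\Pi\rho_0(y)/q+O(|q|^{-2})$ in $\mathcal S_9$. Integration in $y$ and Cauchy's estimate give $\partial_qS=O(|q|^{-2})$ in $\mathcal S_8$. Hence
$$
\psi=\big(0,\ \Pi\rho_0(y)/v\big)+O(|v|^{-2})\qquad\text{in }\mathcal S_7 .
$$
The leading term is real for real arguments, so it drops out of the holomorphic continuation of $\operatorname{Im}\psi$. Thus $K=O(|v|^{-2})$ in $\mathcal S_6$, and the Paley–Wiener theorem applies to $vK$. ∎

### 5.2 Solution of the fixed-point problem

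Let $\mathbf T_t$ be the multiplier with symbol $i\operatorname{sgn}(\eta-kt)$. For $t=\pm\infty$ we take the pointwise limit of the symbol. These operators preserve real functions.

**Proposition 1 (Existence, uniqueness and limits).** *For every $t\in[-\infty,\infty]$, the equation*
$$
Z=\mathbf T_t\,(K[Z]) \tag{13}
$$
*has a unique solution with $\|Z\|_5\le1/20$. It is real, continuous in $t$, and satisfies*
$$
\|Z(t)\|_5\le C\delta,\qquad\|Z(t)-Z(\pm\infty)\|_2\le C\delta e^{-\sigma|t|/4}\quad(\pm t\ge0). \tag{14}
$$

*Proof.* Existence, uniqueness, reality and the first bound are Lemma 2. The contraction estimate gives, for $j\le5$,
$$
\|Z(t)-Z(t')\|_j\le2\,\big\|(\mathbf T_t-\mathbf T_{t'})(K[Z(t')])\big\|_j .
$$
Continuity follows by dominated convergence. For $\pm t\ge0$, the symbols of $\mathbf T_t$ and $\mathbf T_{\pm\infty}$ differ only where $k\neq0$ and $|\eta|\ge|kt|\ge|t|$. So their difference has norm at most $2e^{-3\sigma|t|/10}$ from $A_5$ to $A_2$. ∎

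We set
$$
z(t,x,v)=Z(t,x-vt,v),\qquad\xi=(x-vt,v)+z,\qquad(X,V)=\Theta(\xi).
$$

### 5.3 Continuity and differentiability

To differentiate in time we work at fixed $(t,x)$, where the operator is the fixed Hilbert transform $\mathbf T$.

**Lemma 7 (Differentiability).** *The function $\xi$ solves (8). The map $(t,x)\mapsto z(t,x,\cdot)\in\mathcal W^2$ is $C^1$, and $(t,x)\mapsto\partial_vz(t,x,\cdot)\in\mathcal W^2$ is continuous.*

*Proof.* Let $\mathbf r_{t,x}G(v)=G(x-vt,v)$. Its Fourier transform is $\sum_ke^{ikx}\hat G(k,\eta+kt)$. Thus $\mathbf r_{t,x}:A_0\to\mathcal W$ is an algebra homomorphism of norm at most one, strongly continuous in $(t,x)$, and $\mathbf r_{t,x}\mathbf T_t=\mathbf T\mathbf r_{t,x}$. Applying it to (13) gives (8). The last claim follows from $\partial_vz=\mathbf r_{t,x}(\partial_v-t\partial_y)Z(t)$.

For $G\in A_1$ put
$$
\mathcal N_G(t,x,z)=G\big((x-vt,v)+z\big)=\sum_\alpha(\mathbf r_{t,x}\partial^\alpha G)\,z^\alpha/\alpha! .
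$$
As in Lemma 1, the series converges uniformly on the ball $\max(\|z_1\|_{\mathcal W}/\tau,\|z_2\|_{\mathcal W}/\sigma)\le1/20$. So $\mathcal N_G$ is jointly continuous there, and $\mathbf T\mathcal N_K$ contracts in $z$ at rate $1/2$.

The partial derivatives of $\mathcal N_K$, computed pointwise in $v$, are
$$
\partial_{z_i}\mathcal N_K=\mathcal N_{\partial_iK},\qquad\partial_x\mathcal N_K=\mathcal N_{\partial_1K},\qquad
\partial_t\mathcal N_K=-v\,\mathcal N_{\partial_1K}=z_2\,\mathcal N_{\partial_1K}-\mathcal N_{\partial_1(vK)} .
$$
By Lemma 6, all are continuous with values in $\mathcal W^2$. Hence $\mathcal N_K$ is $C^1$. The fixed point lies in the interior of the ball, and the implicit function theorem applies. ∎

### 5.4 Initial condition

**Lemma 8 (Initial condition).** *At $t=0$ we have $(X,V)=(x,v)$.*

*Proof.* Since $\psi$ lies in $A_7^+$, we have $\operatorname{Re}\psi=\mathbf T_0\operatorname{Im}\psi=\mathbf T_0(K[\operatorname{Re}\psi])$. By uniqueness $Z(0)=\operatorname{Re}\psi$, and $\Theta$ inverts $\mathrm{id}+\operatorname{Re}\psi$. ∎

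## 6 Existence, uniqueness and damping of solutions

We now prove Theorem 1, with $f=f_0(X,V)$.

### 6.1 Existence and damping

*The estimates.* The profile of $f$ is $h(t)=f_0[u(t)]$, where $u=Z+\theta[Z]$. By Lemma 1, $u$ satisfies the same bounds (14) as $Z$. Lemma 1 then gives (4), with $f_\pm=f_0[u(\pm\infty)]$.

The map $\mathrm{id}+u(t)$ sends $\mathcal S_5$ into $\mathcal S_6$ and moves $v$ by at most $C\delta\sigma$. Therefore
$$
|h(t,y,v)-\mu(v)|\le C(\delta+|g|_{\sigma,\tau})(1+|v|)^{-3}\qquad\text{in }\mathcal S_5. \tag{15}
$$
By Lemma 7, (15) and Cauchy's estimates, $f$ has the regularity and decay of an analytic solution. For $k\ne0$,
$$
\hat\rho_k(t)=\frac1{2\pi}\iint(h-\mu)\,e^{-ik(y+vt)}\,dy\,dv .
$$
Moving both contours to the edge of $\mathcal S_5$ gives (3). It remains to verify the equation.

*The function $f$ is transported by a force field.* By (8), the pair $\zeta=z+iK(\xi)=(1-i\mathbf T)z$ has components in $\mathcal W^+$. By Lemma 7, so do its first derivatives. By (12),
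$$
(m,q):=(x-vt+\zeta_1,\ v+\zeta_2)=\Psi(X,V).
$$
For $a,b\in\{t,x,v\}$ let $J_{ab}=\partial_am\,\partial_bq-\partial_bm\,\partial_aq$. As $\det\nabla\Psi=1$, this equals $\partial_aX\,\partial_bV-\partial_bX\,\partial_aV$, and so it is real. On the other hand,
$$
J_{xv}-1\in\mathcal W^+,\qquad J_{vt}-v\in v\,\partial_v\zeta_2+\mathcal W^+,\qquad J_{tx}\in-v\,\partial_x\zeta_2+\mathcal W^+ .
$$
By Lemma 3, these three functions do not depend on $v$. The first tends to zero at infinity, so it vanishes. The second equals $\lim_{v\to\infty}v\,\partial_v\zeta_2$, which vanishes because $\zeta_2$ is bounded. Call the third $F(t,x)$; it is real and continuous.

For $\phi=X$ or $\phi=V$ we have $J_{xv}\partial_t\phi+J_{vt}\partial_x\phi+J_{tx}\partial_v\phi=0$, as this is a determinant with two equal rows. Thus every $C^1$ function of $(X,V)$ satisfies
$$
\partial_t\phi+v\,\partial_x\phi+F\,\partial_v\phi=0. \tag{16}
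$$

*The force is $-\partial_x\rho$.* Let $\lambda=\lambda_0(X,V)$. By Lemma 6, $\lambda=\Lambda(q)$, that is,
$$
\lambda-v=\zeta_2+\sum_{n\ge0}\ell^{(n)}\zeta_2^n/n! .
$$
Hence $\lambda-v$ is a $C^1$ function of $(t,x)$ with values in $\mathcal W^+$, and its $v$-derivative lies in $\mathcal W^+$. Its imaginary part is $-\pi f_0(X,V)=-\pi f$. Therefore $\lambda-v=\mathcal Cf$.

It follows that $p+\mathcal Cf$ and its first derivatives extend continuously to $\operatorname{Im}p=0$. By Lemma 4, the expression $(\partial_t+p\partial_x+F\partial_p)(p+\mathcal Cf)$ equals $F+\partial_x\rho$ for $\operatorname{Im}p>0$. By (16) it vanishes on the real axis. So $F=-\partial_x\rho$, and $f$ solves (1). Its initial datum is $f_0$ by Lemma 8.

### 6.2 Uniqueness

This is the usual Cauchy–Kovalevskaya argument. The profile of a solution satisfies
$$
\partial_th=(\partial_x\rho)(t,y+vt)\,(\partial_v-t\partial_y)h .
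$$
Consider two analytic solutions on a bounded time interval, which agree at time $t_0$. Their profiles $h,h'$ are bounded in $|\cdot|_{2s_0,2s_0}$ for some $s_0>0$. Put $n(t,s)=|h(t)-h'(t)|_{s,s}$.

By a shift of contour, the difference of the densities is at most a constant times $n(t,s)$ for $|\operatorname{Im}x|\le s(1+|t|)$. Cauchy's estimates then give, for $0\le s<s'\le s_0$,
$$
n(t,s)\le\frac{M}{s'-s}\Big|\int_{t_0}^tn(t',s')\,dt'\Big|,
$$
with $M$ independent of $t_0$. Iterating $j$ times with steps $s_0/j$ bounds $n(t,0)$ by a constant times $(Mj|t-t_0|/s_0)^j/j!$. This tends to zero if $|t-t_0|<s_0/(eM)$. Finitely many such steps cover the interval. Theorem 1 is proved. ∎

## 7 Consequences of the conservation laws

### 7.1 Conserved quantities and the final state

The lemmas of this section require neither smallness nor analyticity in $v$.

**Lemma 9 (Inversion).** *Let $\phi\in L^2(\mathbb R)$ be real with $|\phi|\le B$, and let $\operatorname{Im}\lambda>3\pi B>0$. Then $p+\mathcal C\phi(p)=\lambda$ has a unique solution $p_\phi(\lambda)$ in $\operatorname{Im}p\ge2\pi B$. It is holomorphic in $\lambda$, and*
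$$
|\operatorname{Im}(p_\phi-\lambda)|\le\pi B,\qquad|p_\phi-\lambda|^2\le\|\phi\|_{L^2}^2/(2B).
$$
*If $\phi'$ is another such function, then $|p_{\phi'}-p_\phi|\le2|\mathcal C(\phi'-\phi)(p_\phi)|$. In particular, $p_\phi(\lambda)$ is continuous under weak $L^2$ convergence of such functions.*

*Proof.* We have
$$
|\operatorname{Im}\mathcal C\phi|\le\pi B,\qquad|\partial_p\mathcal C\phi|\le\frac{\pi B}{\operatorname{Im}p},\qquad|\mathcal C\phi|^2\le\frac{\pi\|\phi\|_{L^2}^2}{\operatorname{Im}p}.
$$
So $p\mapsto\lambda-\mathcal C\phi(p)$ maps the stated half-plane to itself and contracts at rate $1/2$. ∎

A classical solution conserves $\iint\beta(f)\,dx\,dv$ for every $\beta\in C^1$ with $\beta(0)=0$. Hence it conserves its mass, its $L^2$ norm, and its upper and lower bounds. Fix $B>0$ with $|f_0|\le B$, and put $p(t,x,\lambda)=p_{f(t,x,\cdot)}(\lambda)$.

**Lemma 10 (The density controls all conserved densities).** *For a classical solution, $I(\lambda)=\langle p\rangle$ does not depend on time. Further, with $M$ independent of $T$ and $\lambda$,*
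$$
\int_0^T\langle|p-I|^2\rangle\,dt\le M+\int_0^T\langle|\Pi\rho|\rangle\,dt. \tag{17}
$$

*Proof.* Lemma 4 with $F=-\partial_x\rho$ and implicit differentiation give (7). Hence $I$ is conserved.

Let $w=p-I$, and let the height field $N$ be its mean-zero primitive in $x$. Then $\partial_tN=-\Pi\big(\tfrac12(p+I)w+\rho\big)$. Integrating by parts, we find
$$
\frac12\frac d{dt}\operatorname{Im}\langle N\bar w\rangle=\operatorname{Im}\langle\partial_tN\,\bar w\rangle
=-\frac12\big\langle\operatorname{Im}(p+I)\,|w|^2\big\rangle+\langle\Pi\rho\,\operatorname{Im}w\rangle .
$$
By Lemma 9, the right-hand side is at most $-2\pi B\langle|w|^2\rangle+2\pi B\langle|\Pi\rho|\rangle$. Also $|\langle N\bar w\rangle|\le\langle|w|^2\rangle\le\langle|p-\lambda|^2\rangle$, which is bounded in terms of the conserved $L^2$ norm. Integrate in time. ∎

*Proof of Theorem 2.* By (4), (15) and the Riemann–Lebesgue lemma, $f(t,x,\cdot)$ is bounded in $L^2\cap L^\infty$ uniformly in $(t,x)$, and converges weakly to $\langle f_\pm\rangle$ as $t\to\pm\infty$. By Lemma 9 and dominated convergence, the conserved function $I$ equals $p_{\langle f_\pm\rangle}$ for either sign. ∎

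For $f_0\ge0$ we introduce the following condition.

**(H)** *Equation (5) has a solution with $0\le f_\infty\le\sup f_0$ and $\int f_\infty\,dv\le\langle\rho_0\rangle$.*

**Lemma 11 (A necessary condition).** *Every damped $f_0\ge0$ satisfies* (H). *The data satisfying* (H) *form a closed subset of $\mathcal X_\omega$.*

*Proof.* Choose distinct $\lambda_j$ converging to a point of $\operatorname{Im}\lambda>3\pi B$. By (6) and (17), the space-time averages of
$$
|\Pi\rho|+\sum_j2^{-j}|p(t,x,\lambda_j)-I(\lambda_j)|^2
$$
have lower limit zero. So this function tends to zero along some sequence $(t_n,x_n)$.

The functions $f(t_n,x_n,\cdot)$ lie between $0$ and $\sup f_0$, and their masses tend to $\langle\rho_0\rangle$. A subsequence converges weakly in $L^2$ to some $f_\infty$ obeying the bounds in (H). By Lemma 9, $p_{f_\infty}(\lambda_j)=I(\lambda_j)$ for all $j$. The identity theorem gives (5).

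Convergence in $\mathcal X_\omega$ implies uniform convergence of $(1+v^2)f_0$. Hence $\sup f_0$, $\langle\rho_0\rangle$ and the right-hand side of (5) converge. A weak limit of the corresponding functions $f_\infty$ proves closedness. ∎

### 7.2 The linearised obstruction

Let $f_0\ge0$ be a trigonometric polynomial in the space variable, with $(1+v^2)f_0$ bounded and continuous. We perturb it using
$$
\phi_{k,n}(y,v)=e^{i(ky+nv)}(v+i)^{-4},\qquad k\in\mathbb Z,\quad n=0,1,2,\dots
$$
Let $L$ bound $\int\big(|f_0(y,v)|+(1+v^2)^{-2}\big)dv$ for $|\operatorname{Im}y|\le1$. Put $B=\sup f_0+1$ and $R=2L+3\pi B+3$.

Let $\phi$ be the real or imaginary part of $\phi_{k,n}$. Put $f_s=f_0+s\phi$, with $s$ complex and $|s|\le1$. Then $|\mathcal Cf_s|\le L/\operatorname{Im}p$ and $|\partial_p\mathcal Cf_s|\le L/(\operatorname{Im}p)^2$. For $\operatorname{Im}q>R$, the equation
$$
U_s=-\Pi\,\mathcal Cf_s(y,q+U_s)
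$$
is therefore a contraction on continuous functions of $y$ bounded by $1$. Its solution is holomorphic in $(s,q)$. For $s=0$ the same argument applies to periodic holomorphic functions on $|\operatorname{Im}y|<1$. With $P=q+U_0$, define
$$
\Phi_n(y,q)=e^{inP}(P+i)^{-4}\,\partial_qP,\qquad\Phi_{k,n}(q)=\langle e^{iky}\Phi_n\rangle .
$$

**Lemma 12 (Forced continuation).** *Let $0<s_{k,n}\le1$. Suppose that $f_0+s\operatorname{Re}\phi_{k,n}$ and $f_0+s\operatorname{Im}\phi_{k,n}$ are non-negative and satisfy* (H) *for all real $|s|\le s_{k,n}$. Then $\Phi_{k,n}$ extends holomorphically to $\operatorname{Im}q>0$. For every $b>0$ there is $C_b$, independent of $k$ and $n$, such that*
$$
|\Phi_{k,n}(q)|\le C_b/s_{k,n}\qquad(\operatorname{Im}q\ge b). \tag{18}
$$

*Proof.* Put $P_s=q+U_s$ and $\Lambda_s=q+\langle\mathcal Cf_s(y,P_s)\rangle$. Then $|\Lambda_s-q|\le L/(R-1)\le\min(L,1)$, and
$$
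P_s+\mathcal Cf_s(y,P_s)=\Lambda_s(q),\qquad\langle P_s\rangle=q. \tag{19}
$$
For real $|s|\le s_{k,n}$, let $f_{\infty,s}$ be given by (H). By (19) and (5), $q=p_{f_{\infty,s}}(\Lambda_s(q))$. This means that
$$
\Lambda_s(q)-q=\mathcal Cf_{\infty,s}(q).
$$
The right-hand side is holomorphic for all $\operatorname{Im}q>0$, and bounded by $L/\operatorname{Im}q$. Apply Lemma 13 of the Appendix, after rescaling $s$ by $s_{k,n}$. It shows that $\dot\Lambda=\partial_s\Lambda_s|_{s=0}$ extends to $\operatorname{Im}q>0$, with a bound of the form (18).

Differentiating (19) in $s$ and in $q$, at $s=0$, gives
$$
\dot P\,\partial_q\Lambda_0+\mathcal C\phi(y,P)\,\partial_qP=\dot\Lambda\,\partial_qP .
$$
As $\langle\dot P\rangle=0$ and $\langle\partial_qP\rangle=1$, we obtain $\dot\Lambda=\langle\mathcal C\phi(y,P)\,\partial_qP\rangle$. Combine the two choices of $\phi$, and use $\mathcal C\phi_{k,n}=-2\pi i\,\phi_{k,n}$. ∎

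### 7.3 Failure of damping

*Proof of Theorem 3.* By Lemma 11, it suffices to show that (H) cannot hold on a non-empty open subset of $\mathcal X_\omega$. Suppose it does.

Take a Fejér mean in $x$ of an element of this subset. Add a small positive multiple of $(2+\cos jx)(1+v^2)^{-2}$, with $j$ larger than the degree of that mean. This produces an $f_0$ in the subset which is a trigonometric polynomial in $x$, is not independent of $x$, and dominates a positive multiple of $(1+v^2)^{-2}=|\phi_{k,n}|$.

By subadditivity of $\omega$, the real and imaginary parts of $\phi_{k,n}$ have norm $O(e^{\omega(|k|)+\omega(n)})$. So Lemma 12 applies to all $k,n$, with $s_{k,n}=c\,e^{-\omega(|k|)-\omega(n)}$ for some $c>0$.

For $\operatorname{Im}q\ge R+1$ and $|\operatorname{Im}y|<1$, we have $\operatorname{Im}P\ge0$ and $|\partial_qP|\le2$. Hence $|\Phi_{k,n}|\le2e^{-|k|}$ for $\operatorname{Im}q\ge R+1$. Interpolating with (18), by means of (22) in the Appendix, we find for $0<b\le1$ that
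$$
|\Phi_{k,n}(q)|\le C_b'\,e^{\omega(n)+\omega(|k|)-c_b|k|}\qquad(\operatorname{Im}q\ge b),\qquad c_b>0 .
$$
This is summable in $k$. Thus, for every real $y$, the function $\Phi_n(y,\cdot)$ extends to $\operatorname{Im}q>0$, with
$$
|\Phi_n(y,q)|\le C_b''\,e^{\omega(n)}\qquad(\operatorname{Im}q\ge b). \tag{20}
$$

Fix $y$. The function $\Phi_0$ does not vanish identically, so $E=\Phi_1/\Phi_0$ is meromorphic. It equals $e^{iP}$ for $\operatorname{Im}q>R$, and $\Phi_n=E^n\Phi_0$ by continuation. Take $n$-th roots in (20) and use $\omega(n)=o(n)$. This gives $|E|\le1$ away from the zeros of $\Phi_0$. Hence $E$ is holomorphic and bounded by $1$ in the upper half-plane.

The function $e^{-iq}E$ is bounded by $e^{\operatorname{Im}q}$. For $\operatorname{Im}q>R$ it equals $e^{iU_0}$, which is bounded by $e$. It is therefore bounded in the whole half-plane, and the Phragmén–Lindelöf principle bounds it by $1$. In other words,
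$$
\operatorname{Im}U_0(y,q)\ge0\qquad(y\in\mathbb T,\ \operatorname{Im}q>R).
$$
Since $\langle U_0\rangle=0$, the imaginary part vanishes identically. So $U_0(y,\cdot)$ is constant, and the constant is zero as $U_0\to0$ when $\operatorname{Im}q\to\infty$. By (19), $\mathcal Cf_0$ does not depend on $y$. Then neither does $f_0$, a contradiction. ∎

*Proof of Theorem 4.* Take $f_0=\mu+\varepsilon(2+\cos x)(1+v^2)^{-2}$ with $\varepsilon$ small, and apply Lemma 5 with widths $(\sigma_0,1)$. By uniqueness for the contraction of Section 7.2, the resulting $U$ agrees with $U_0$ for $\operatorname{Im}q>R$. So the formula defining $\Phi_n$, with $P=q+U$, provides its continuation to $\operatorname{Im}q>0$.

For $|\operatorname{Im}y|\le9/10$ and $\operatorname{Im}q\ge0$, Lemma 5 and Cauchy's estimate give
$$
|U|+|\partial_qU|\le c_2\varepsilon,\qquad U=-\varepsilon\,a(q)\cos y+O(\varepsilon^2),\qquad a=D^{-1}\mathcal C\big((1+v^2)^{-2}\big).
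$$
The function $a\in\mathcal W^+$ is non-zero, so by Lemma 3 it is non-real at some real $q_*$. Put $c_1=|\operatorname{Im}a(q_*)|/3$ and $q_1=q_*+ic_1\varepsilon$. For one of $y_*\in\{0,\pi\}$ and all small $\varepsilon$, we have $\operatorname{Im}P(y_*,q_1)\le-c_1\varepsilon$. Hence
$$
|\Phi_n(y_*,q_1)|\ge c\,e^{c_1\varepsilon n},\qquad|\Phi_{k,n}(q_1)|\le Ce^{c_2\varepsilon n-9|k|/10}, \tag{21}
$$
with $c>0$.

Given small $\sigma$, choose $\varepsilon=3\sigma/c_1$. Let $\tau\le\tau_1:=\min(1/3,\,c_1/(9c_2))$ and $s_{k,n}=\varepsilon e^{-\tau|k|-\sigma n}$. All the data appearing in Lemma 12 are then non-negative, and of the form $\mu+g$ with $\|g\|_{\sigma,\tau}\le C\varepsilon$ and $|g|_{\sigma,\tau}<\infty$.

Suppose all of them are damped. Lemmas 11 and 12 give $|\Phi_{k,n}(q_1)|\le C_\varepsilon e^{\tau|k|+\sigma n}$. Take the geometric mean of this bound and the second bound in (21), with weights $1-3\tau$ and $3\tau$:
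$$
|\Phi_{k,n}(q_1)|\le C_\varepsilon'\,e^{(\sigma+3\tau c_2\varepsilon)n-\tau|k|}\le C_\varepsilon'\,e^{2c_1\varepsilon n/3-\tau|k|}.
$$
Summing over $k$ contradicts the first bound in (21) for large $n$. So one of these data is not damped. ∎

## 8 Conclusion

We have determined the regularity at which Landau damping holds for the Vlasov–Benney equation on the circle. Near a stable equilibrium it holds for analytic data, with a strip in velocity proportional to the perturbation. It fails for generic data in each of the weaker classes $\mathcal X_\omega$. Both statements come from the same conserved densities. When they can be continued to the real axis, their height field gives a contraction valid for all times. Conversely, damping forces a continuation of their mean that generic non-analytic data do not admit.

Several questions remain. We have proved uniqueness only among analytic solutions, and we do not know whether the undamped data break down in finite time. The method also relies on integrability, so it does not directly cover higher dimensions or a non-zero screening length.

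## Appendix A: Continuation of a derivative

Let $0<b\le1\le R$ and $0<\epsilon\le1$, and let $a$ be holomorphic for $\operatorname{Im}q>0$. Suppose $|a|\le A$ for $\operatorname{Im}q\ge b/2$, and $|a|\le A\epsilon$ for $\operatorname{Im}q\ge R+1$. Hadamard's three-lines theorem gives
$$
|a(q)|\le A\,\epsilon^{\,b/(2R+2)}\qquad(\operatorname{Im}q\ge b). \tag{22}
$$
The next lemma is a special case of Bernstein's classical theorem on separate analyticity. We include the proof because we need the uniform bound.

**Lemma 13.** *Let $G(s,q)$ be holomorphic and bounded by $L$ for $|s|<1$, $\operatorname{Im}q>R$. Suppose that, for real $s$, $G(s,\cdot)$ extends holomorphically to $\operatorname{Im}q>0$ with $|G|\le L/\operatorname{Im}q$. Then $\partial_sG(0,\cdot)$ extends holomorphically to $\operatorname{Im}q>0$. On $\operatorname{Im}q\ge b$ it is bounded in terms of $L$, $R$ and $b$ only.*

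*Proof.* By Vitali's theorem, the extension is jointly continuous. Hence the coefficients in
$$
G(\tfrac12\cos\vartheta,q)\sim\sum_{j\ge0}a_j(q)\cos j\vartheta
$$
are holomorphic for $\operatorname{Im}q>0$, with $|a_j|\le2L/\operatorname{Im}q$. For $\operatorname{Im}q>R$, moving $\vartheta$ to $|\operatorname{Im}\vartheta|=\log2$ gives $|a_j|\le2L\,2^{-j}$. By (22), the $a_j$ decay exponentially in $j$, uniformly on $\operatorname{Im}q\ge b$. The series $2\sum_jj\,a_j(q)\sin(j\pi/2)$ is the required extension. ∎

## References

1. C. Mouhot, C. Villani, On Landau damping, *Acta Math.* 207 (2011).
2. J. Bedrossian, N. Masmoudi, C. Mouhot, Landau damping: paraproducts and Gevrey regularity, *Ann. PDE* 2 (2016).
3. E. Grenier, T. Nguyen, I. Rodnianski, Landau damping for analytic and Gevrey data, *Math. Res. Lett.* 28 (2021).
4. A. Ionescu, B. Pausader, X. Wang, K. Widmayer, Nonlinear Landau damping and wave operators in sharp Gevrey spaces, arXiv preprint (2024).
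5. Z. Lin, C. Zeng, BGK waves and nonlinear Landau damping, *Commun. Math. Phys.* 306 (2011).
6. J. Bedrossian, Nonlinear echoes and Landau damping with insufficient regularity, *Tunis. J. Math.* 3 (2021).
7. D. J. Benney, Some properties of long nonlinear waves, *Stud. Appl. Math.* 52 (1973).
8. V. E. Zakharov, Benney equations and quasiclassical approximation in the method of the inverse problem, *Funct. Anal. Appl.* 14 (1980).
9. J. Gibbons, Collisionless Boltzmann equations and integrable moment equations, *Physica D* 3 (1981).
10. P.-E. Jabin, A. Nouri, Analytic solutions to a strongly nonlinear Vlasov equation, *C. R. Math.* 349 (2011).
11. C. Bardos, N. Besse, The Cauchy problem for the Vlasov–Dirac–Benney equation and related issues in fluid mechanics and semi-classical limits, *Kinet. Relat. Models* 6 (2013).
12. D. Han-Kwan, F. Rousset, Quasineutral limit for Vlasov–Poisson with Penrose stable data, *Ann. Sci. Éc. Norm. Supér.* 49 (2016).
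13. C. Bardos, A. Nouri, A Vlasov equation with Dirac potential used in fusion plasmas, *J. Math. Phys.* 53 (2012).
14. D. Han-Kwan, T. Nguyen, Ill-posedness of the hydrostatic Euler and singular Vlasov equations, *Arch. Ration. Mech. Anal.* 221 (2016).
15. F. Hübner, B. Doyon, Existence and uniqueness of solutions to the generalized hydrodynamics equation, arXiv preprint (2024).
16. J. Gibbons, Y. Kodama, Solving dispersionless Lax equations, in *Singular Limits of Dispersive Waves*, Plenum (1994).
17. K. Takasaki, T. Takebe, Integrable hierarchies and dispersionless limit, *Rev. Math. Phys.* 7 (1995).
18. S. V. Manakov, P. M. Santini, On the solutions of the dKP equation: the nonlinear Riemann–Hilbert problem, longtime behaviour, implicit solutions and wave breaking, *J. Phys. A* 41 (2008).
19. C. LeBrun, L. J. Mason, Zoll manifolds and complex surfaces, *J. Differential Geom.* 61 (2002).
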